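# Spin-singlet condensation of dilute spin-1 bosons in a cubic optical lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spin-1 bosons with antiferromagnetic interactions in a cubic optical lattice have a spin-singlet condensate phase in the thermodynamic limit. For every ratio $U_2/U_0>1/2$ there is an open region of the $(t,\mu)$ plane, at weak tunneling and low filling, where every ground state of the Bose-Hubbard model has off-diagonal long-range order of singlet pairs. The condensed fraction has a lower bound independent of the density, the tunneling and the volume. In the same region, single-atom, spin and nematic correlations decay exponentially. The proof uses no mean-field approximation and no truncation of the occupation numbers.

Antiferromagnetic interactions can bind spin-1 bosons into singlet pairs. Demler and Zhou proposed that in an optical lattice these pairs may condense while single atoms do not [1]. This spin-singlet condensate (SSC) has been studied by effective field theories [1,2] and by mean-field theory for quantum rotors [3], alongside work on singlet and nematic insulators [4] and quantum Monte Carlo studies in one and two dimensions [5]. In three dimensions, Li, He and Hofstetter found it with bosonic dynamical mean-field theory, between the even Mott lobes and for $U_2/U_0>0.5$ [6]. These treatments of the SSC are approximate. The exact results of Katsura and Tasaki [7] determine the spin of the finite-volume ground state, but not its long-range order. Reflection positivity proves condensation for half-filled hard-core bosons [8], but it needs a particle-hole symmetry that the spin-1 model lacks.

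Here we prove that the SSC exists in the model of Ref. [6], throughout the range $U_2/U_0>1/2$ reported there. We work at zero temperature, next to the empty Mott lobe, with all parameters held fixed as the volume grows.

On the torus $(\mathbb Z/L\mathbb Z)^3$ the Hamiltonian is

$$
-t\sum_{\langle xy\rangle,\sigma}(b^\dagger_{x\sigma}b_{y\sigma}+{\rm H.c.})+\sum_x\Big[\frac{U_0}{2}n_x(n_x-1)+\frac{U_2}{2}({\bf S}_x^2-2n_x)-\mu n_x\Big]. \tag{1}
$$

We use the Cartesian components $a_{x\alpha}$ and call $\alpha=1,2,3$ the color. The operator $\Theta_x=\sum_\alpha a_{x\alpha}^2=b_{x0}^2-2b_{x,1}b_{x,-1}$ removes a singlet pair, and ${\bf S}_x^2=n_x(n_x+1)-\Theta_x^\dagger\Theta_x$. The nematic tensor is $Q^{\alpha\beta}=\frac12(a^\dagger_\alpha a_\beta+a^\dagger_\beta a_\alpha)-\frac13\delta_{\alpha\beta}n$. Distances are measured in the maximum norm.

At $t=0$, two atoms bind when $D=2U_2-U_0>0$. In that case we set

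$$
J=\frac{2t^2}{D},\qquad \lambda=\frac{D}{2t},\qquad \mu=\frac{U_0}{2}-U_2-\Big(6-\frac\nu2\Big)J, \tag{2}
$$

which defines $\nu$. In units of $J$, the Hamiltonian becomes

$$
H=\lambda^2\sum_x h_x-\lambda\sum_bY_b+\Big(6-\frac\nu2\Big)\sum_xn_x,\qquad h_x=\frac{U_0n_x(n_x-2)+U_2{\bf S}_x^2}{D},
$$

where $Y_b=\sum_\alpha a^\dagger_{x\alpha}a_{y\alpha}+{\rm H.c.}$ for the bond $b=\langle xy\rangle$. The kernel of $h_x$ is spanned by the vacuum and the singlet pair, which we call the *low* states. On their orthogonal complement, $c(1+n_x^2)\le h_x\le Cn_x^2$.

Our strategy for the long-range order comes from the recent proof of condensation in the dilute hard-sphere gas [9]. That proof divides space into healing-length cells, bounds the joint probability of bad cells, and changes world lines along random routes that detour around them. The averaging over routes goes back to Refs. [10,11]. The theorem of Ref. [9] concerns elementary continuum particles with a purely repulsive interaction, and we use none of its estimates. Our particles are bound states that can break up, and they may attract each other on neighboring sites. We supply the energy and world-line estimates for this situation, and we reduce the resampling exactly to independent coin tosses.

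***Zero temperature —*** Our result is the following.

**Theorem.** *Let $U_2>U_0/2>0$. There are positive constants $c,C,\nu_0$, depending only on $U_2/U_0$, with the following property. For every compact interval $I\subset(0,\nu_0]$ there are $\lambda_0,L_0$ such that, for $\nu\in I$, $\lambda\ge\lambda_0$ and $L\ge L_0$, every ground state of (1) in Fock space satisfies*

$$
c\nu\le L^{-3}\sum_x\langle n_x\rangle\le C\nu, \tag{3}
$$

$$
L^{-6}\sum_{x,y}\langle\Theta_x^\dagger\Theta_y\rangle\ge c\nu, \tag{4}
$$

$$
\Big|\sum_\sigma\langle b^\dagger_{x\sigma}b_{y\sigma}\rangle\Big|+|\langle{\bf S}_x\cdot{\bf S}_y\rangle|+\Big|\sum_{\alpha\beta}\langle Q_x^{\alpha\beta}Q_y^{\alpha\beta}\rangle\Big|\le Ce^{-|x-y|}. \tag{5}
$$

By (3) and (4), a fixed fraction of the atoms is condensed in pairs. By (5), all eigenvalues of the one-body density matrix stay bounded as $L\to\infty$.

Below, $c$ and $C$ depend only on $U_2/U_0$ unless other arguments are shown. A term $o(1)$ vanishes as $\lambda\to\infty$ with the other parameters fixed, uniformly in large $L$ and in $\nu\in I$.

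In the color occupation basis, $H$ has nonpositive off-diagonal elements. It is irreducible in each sector of fixed atom number and fixed parities of the three color numbers. The observables that we estimate preserve these sectors. By the Perron-Frobenius theorem, it therefore suffices to treat a ground state $\psi\ge0$ in one sector. We write $E(H')$ for the ground energy of an operator $H'$ in Fock space, and $E_0=E(H)$.

***Strong coupling —*** We shall need modified Hamiltonians

$$
H'=\sum_x(\lambda^2h'_x+v_x)-\lambda\sum_bg_bY_b .
$$

Here $h'_x$ acts on site $x$, with $h_x/4\le h'_x\le h_x$. The terms $v_x$ and $g_b$ are diagonal in the occupation basis and have range at most $r_0$. They obey $|v_x|\le A(1+n_x)$ and $0\le g_b\le A$. The factor $g_b$ depends only on the numbers $n_z$ and commutes with $Y_b$.

**Lemma 1.** *For large $\lambda$, every ground state of $H'$ has $\lambda^2\langle h_x\rangle+\lambda|\langle g_bY_b\rangle|\le C(A,r_0)$.*

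*Proof.* Let $P_b$ project onto the low states of both ends of $b$. Then $P_bY_bP_b=0$, the operator $Y_bP_b$ is bounded, and $\pm(1-P_b)Y_b(1-P_b)\le C(h_x+h_y)$. Hence any state with $\max_x\langle h_x\rangle\le m$ has $|\langle g_bY_b\rangle|\le CA(\sqrt m+m)$.

In a ground state, let $m$ be this maximum, and reset a maximizing site to the vacuum. The energy cannot decrease, so $\lambda^2m/4\le C(A,r_0)(\lambda\sqrt m+\lambda m+1+m)$. This gives $m=O(\lambda^{-2})$. ∎

On low states, let $m_x\in\{0,1\}$ count pairs and let $X_b$ move a pair across $b$. For a bond with one pair, $Y_b$ produces two single atoms, with squared norm $2$ and $h_x+h_y=2$. For a bond with two pairs it produces occupations $(3,1)$ or $(1,3)$, with total squared norm $2\cdot3\cdot\frac23\cdot\frac53=\frac{20}3$ and $h_x+h_y=2(U_0+2U_2)/D$. Therefore

$$
-P_bY_b(h_x+h_y)^{-1}Y_bP_b=K_b-2m_x-2m_y=:\tilde K_b,
$$

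$$
K_b=m_x+m_y-X_b+(\kappa-2)m_xm_y,\qquad \kappa=4-\frac{10}{3}\,\frac{2U_2-U_0}{2U_2+U_0}\in\Big(\frac23,4\Big).
$$

The operator $K_b$ is the nonnegative exclusion form plus $\kappa m_xm_y$.

When $h'_x=h_x$, define $H'_{\rm eff}=\sum_bg_b^2\tilde K_b+\sum_xv_x$, with $v_x$ compressed to the low states. In particular, $H_{\rm eff}=\sum_bK_b-\nu\sum_xm_x$. For a ground state $\Phi$ of $H'$, let $\omega(O)$ be the expectation of a local operator $O$ on low states, extended by zero.

**Lemma 2.** *Let $h'_x=h_x$, and let $\Gamma$ be a quantum channel on the low states of a fixed box $B$. Then*

$$
\omega(\Gamma^*H'_{\rm eff}-H'_{\rm eff})\ge-o(1),\qquad \lambda\langle(g_b-1)Y_b\rangle=-2\,\omega\big(g_b(g_b-1)\tilde K_b\big)+o(1).
$$

*Proof.* We use a local Schrieffer-Wolff transformation [12]. Put $G_b=(h_x+h_y)^{-1}Y_bP_b-{\rm H.c.}$ and $W=\exp(\lambda^{-1}\sum g_bG_b)$, summed over bonds within distance $r_0+1$ of $B$. The generator is bounded and conserves the number $N_{\rm loc}$ of atoms in a fixed neighborhood of $B$.

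Since $[h_x+h_y,G_b]=Y_bP_b+P_bY_b$, the part of $W^\dagger H'W$ that an operation in $B$ can affect consists of:

- the terms $\lambda^2h_x$;
- the terms $-\lambda g_b(1-P_b)Y_b(1-P_b)$;
- terms of order one, bounded by a constant times $1+N_{\rm loc}$;
- a remainder, bounded by a constant times $(1+N_{\rm loc})/\lambda$.

Compressing the terms of order one to the low states gives the corresponding terms of $H'_{\rm eff}$. Products involving two different bonds drop out, because they change the parity of some $n_z$.

Extend $\Gamma$ by first measuring whether all sites of $B$ are low, and doing nothing if they are not. Apply this channel to $W^\dagger\Phi$ and transform back. Lemma 1 and $\|h_z^{1/2}(W^\dagger-1)\Phi\|=O(1/\lambda)$ give $\langle h_z\rangle=O(\lambda^{-2})$ in $W^\dagger\Phi$, and the channel does not change $\langle h_z\rangle$. So the first group of terms is unchanged, and the second is $O(1/\lambda)$ before and after. The third may be compressed with error $O(1/\lambda)$. The energy cannot decrease, which proves the inequality.

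For the identity, expand $\langle[H',(g_b-1)G_b]\rangle=0$, divide by $\lambda$, and compress in the same way. ∎

***Spin and single-atom correlations —*** We now prove (5). Let $o_z$ project onto an odd number of color-1 atoms at $z$. It commutes with $h_z$ and annihilates the low states, so $\gamma o_z\le h_z$ for some $\gamma>0$.

For a set $Z$ of sites, obtain $H_Z$ from $H$ by taking $g_b=A$ on bonds meeting $Z$, and $h'_z=h_z-\gamma o_z/2$ on $Z$. Lemma 1 and the variational principle, applied to $H_Z$ and to $H_Z-\lambda^2h_x/4$, give

$$
E(H_Z)\ge E_0-C(A)|Z|,\qquad \lambda^2h_x/4\le H_Z-E(H_Z)+C(A).
$$

Put $\tau_0=A/\lambda^2$, and let $O$ be $a_1$ or $Q^{12}$. Since $O_x^\dagger O_x\le C(1+h_x)$, the second inequality gives $\|O_xe^{-\tau_0(H_Z-E(H_Z))}\|\le C$ for large $\lambda$.

With $l=|x-y|\ge1$, expand

$$
\langle O_x^\dagger O_y\rangle=\langle\psi|e^{-l\tau_0(H-E_0)}O_x^\dagger O_ye^{-l\tau_0(H-E_0)}|\psi\rangle
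$$

into histories with nonnegative weights. Call a block $\{z\}\times[i\tau_0,(i+1)\tau_0]$ *bad* if it contains an end of a hop, or if $o_z=1$ throughout it.

Color-1 parity changes only at the two insertions and at both ends of a color-1 hop. A line of odd parity therefore runs from $(x,0)$ to $(y,0)$ or to time $\pm l\tau_0$. Every history thus contains a self-avoiding chain of $l$ bad blocks starting next to $(x,0)$. There are at most $2\cdot8^l$ possible chains.

Fix a chain. In each time layer, replace $H$ by $H_Z$, where $Z$ holds the sites of the chain in that layer. No weight decreases. A history in which the whole chain is bad gains a factor at least $q^l$, with $q=\min(A^{1/2},e^{\gamma A/2})$. The modified total weight is at most $Ce^{C(A)\tau_0l}\le C2^l$ for large $\lambda$. Choosing $A$ so that $q\ge16e$ gives $\langle O_x^\dagger O_y\rangle\le Ce^{-l}$.

The matrix elements of $S^3$ are bounded in modulus by those of $2Q^{12}$, so the same estimate holds for $S^3$. The estimates hold in every ground state, and rotations preserve the ground space. Averaging over rotations gives (5).

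***Local density and energy —*** For a set $B$, let $m(B)=\sum_{x\in B}m_x$, $K(B)=\sum_{b\subset B}K_b$ and $\mathcal E(B)=K(B)+\nu m(B)$. If $B$ is a box with sides between $s$ and $2s$, then

$$
K(B)\ge c\,s^{-3}\,m(B)\,\mathbf 1\{m(B)\ge2\}. \tag{6}
$$

This is a lattice version of the local bounds used for the dilute gas [13]. To prove it, fix all pairs but one, and extend the wave function $f$ of that pair by zero on the occupied sites. Effective resistances in a three-dimensional box are bounded, and $f$ vanishes somewhere, so $\sum|f|^2\le Cs^3\sum|\nabla f|^2$. Summed over the choice of pair, the gradient terms are at most $\max(1,2/\kappa)K(B)$.

Put $\xi=\lceil\nu^{-1/2}\rceil$ and take lengths $2\le R<r\le\xi/10$. We use two definitions.

- A hop across $b$ is *exceptional* unless $b$ carries exactly two atoms and no other atom is within distance $R$ of $b$.
- A site is *lonely* if it carries exactly two atoms, of equal color, and no other atom is within distance $r$.

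Consider the following four modifications of $H$. Each is made on an arbitrary set $Z$ of sites and on the bonds meeting $Z$.

- (P1) Take $g_b=e^{\delta\nu}$ and add the potential $-\delta\nu n_x$.
- (P2) Take $g_b=e^{\delta R^{-6}}$ for exceptional hops.
- (P3) Add the potential $-\delta r^{-3}n_x\mathbf 1\{x\text{ is not lonely}\}$.
- (P4) Add the potential $+\delta\nu n_x$.

Apply (6) in boxes of size comparable to $R$ or $r$. It shows that the terms of $H'_{\rm eff}-H_{\rm eff}$ located in a set $B$ lie between $\pm C\delta\,\mathcal E(B')$, where $B'$ is the $(\xi/2)$-neighborhood of $B$. By Lemma 2, the expectation of the corresponding terms of $H'-H$ is at most $C\delta\,\omega(\mathcal E(B'))+o(1)$ in modulus.

**Lemma 3.** *There are $\delta>0$ and an integer $i_0$, depending only on $U_2/U_0$, such that the following holds for small $\nu$ and large $\lambda$. In any ground state of $H$ or of one of these modifications, $\omega(\mathcal E(B))\le C\nu^2|B|$ for boxes with sides at least $\xi$, and $\omega(m(B))\ge c\nu|B|$ for boxes with sides at least $\ell:=i_0\xi$.*

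*Proof.* Let $B_i$ be concentric cubes of side $2i\xi$, with any center, and put $u_i=\omega(K(B_i))$. For $i\ge2$, choose a cutoff $0\le\chi\le1$ that vanishes on $B_i$, equals one outside $B_{i+1}$, and has $|\Delta\chi|\le C\nu$. Apply amplitude damping with amplitude $\chi_x$ at each site. It replaces $m_x$ by $\chi_x^2m_x$, and $K_b$ by

$$
\chi_x\chi_yK_b+(\chi_x-\chi_y)(\chi_xm_x-\chi_ym_y)+(\kappa-2)\chi_x\chi_y(\chi_x\chi_y-1)m_xm_y .
$$

The middle terms sum to $-\sum_x\chi_x(\Delta\chi)_xm_x$. The other two are at most $C\chi_x\chi_yK_b$.

Next fill the emptied cube $B_i$ with the product state $\cos\vartheta_x|0\rangle+\sin\vartheta_x|1\rangle$. Take $\sin^2\vartheta=c_0\nu$ on $B_{i-1}$, and let $\vartheta$ decrease linearly to zero at the boundary of $B_i$. In this state

$$
\langle K_b\rangle=\sin^2(\vartheta_x-\vartheta_y)+\kappa\sin^2\vartheta_x\sin^2\vartheta_y .
$$

The chemical potential gains at least $c_0\nu^2|B_i|/8$. The interaction and the modification cost at most $C(c_0^2+\delta c_0)\nu^2|B_i|$, and the gradient costs at most $C\nu^2i^2\xi^3$. For small $c_0$ and $\delta$, Lemma 2 applied to the combined channel gives

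$$
u_i+c\nu^2|B_i|\le C(u_{i+2}-u_{i-1})+C\nu\,\omega(m(B_{i+2}))+C\nu^2i^2\xi^3. \tag{7}
$$

Subdividing a cube and using (6) gives $m(B)\le C|B|s^{-3}+Cs^3K(B)$. Take $s^3$ to be a small constant times $1/\nu$. Then (7) implies

$$
(1+C)u_{i-1}\le(C+\tfrac12)u_{i+2}+C'\nu^2i^3\xi^3 .
$$

This is a hole-filling inequality [14]. Since $u_i\le C|B_i|$, a number of iterations depending only on $\nu$ gives $u_1\le C\nu^2\xi^3$. The bound on $\mathcal E$ follows by covering.

In particular, $u_{i+2}-u_{i-1}\le C\nu^2i^2\xi^3$. For a sufficiently large fixed $i$, (7) then gives the lower bound on $m$. ∎

Together with Lemma 1, this proves (3).

***World lines —*** Tile the torus by cells $\Lambda_z$ with sides $\ell$ or $\ell+1$. They are indexed by a coarse torus of side $L'$. Let $\Lambda_z^*$ be the $120\ell$-neighborhood of $\Lambda_z$. Put

$$
\mathcal N=\nu\ell^3,\qquad T=\varepsilon/\nu,\qquad r=(\eta/\nu)^{1/3},
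$$

where $\varepsilon$ and $\eta$ are small constants to be chosen. Note that $\mathcal N\to\infty$ as $\nu\to0$.

Label the atoms. The ground state defines a stationary reversible Markov process on labeled configurations, with jump rates $-H(\zeta,\zeta')\psi(\zeta')/\psi(\zeta)$. Its unlabeled configuration at time zero has law $\psi^2$. A history on $[-2T,2T]$ has a Feynman-Kac weight, multiplied by $\psi$ at the two ends. The Feynman-Kac weight factorizes over groups of atoms that never share a site.

Let $\mathfrak m$ be the measure $n_x(\tau)\,d\tau$ plus a unit mass at each end of each hop. For each cell, over the time interval $[-2T,2T]$, define:

- $A_1$, the $\mathfrak m$-mass of $\Lambda_z^*$;
- $A_2$, the number of exceptional hops in $\Lambda_z^*$;
- $A_3$, the time integral of the number of atoms on nonlonely sites of $\Lambda_z^*$;
- $A_4$, the number of atoms in $\Lambda_z$ at time $-\sigma$, averaged over $\sigma\in[T,2T]$;
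- $A_5$, the same average, counting only atoms whose whole path has diameter greater than $\ell$.

Call the cell *regular* if

$$
A_1\le CT\mathcal N,\quad A_2\le CR^6\varepsilon\mathcal N,\quad A_3\le C\eta T\mathcal N,\quad A_4\ge c\mathcal N,\quad A_5\le C\varepsilon\mathcal N. \tag{8}
$$

**Lemma 4.** *The constants in (8) can be chosen so that, for any set $\mathcal Z$ of cells, any one of these inequalities fails on all of $\mathcal Z$ with probability at most $6e^{-c\varepsilon\mathcal N|\mathcal Z|}$.*

*Proof.* Let $V'$ be the potential added in one of (P1)–(P4). On a time interval of length $\theta$, the Feynman-Kac formula gives

$$
\mathbb E\exp\Big(\sum_{\rm hops}\ln g_b-\int V'd\tau\Big)\le e^{-\theta(E(H')-E_0)} .
$$

Also $E(H')-E_0\ge\langle H'-H\rangle$ in a ground state of $H'$.

For (P1)–(P3), take $Z=\bigcup_{z\in\mathcal Z}\Lambda_z^*$. Lemma 3 gives $E(H')-E_0\ge-C\nu\mathcal N|\mathcal Z|$. For (P4), take $Z=\bigcup_{z\in\mathcal Z}\Lambda_z$, which gives $E(H')-E_0\ge c\nu\mathcal N|\mathcal Z|$. The enlarged cells have bounded overlap, so Markov's inequality proves the claims for $A_1,\dots,A_4$.

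For $A_5$, take the first choice of $Z$ and fix a coordinate axis. Give a hop along this axis on a bond meeting $Z$ the value $\varphi=\pm\frac12\sqrt{\delta\nu}$, according to its direction. Give all other jumps the value zero. Let $\mathsf M_i$ be the martingale part of the running sum of these values for atom $i$. Let $\hat{\mathsf M}_i$ be the same object for the reversed process.

The drifts cancel, so twice any increment of the running sum is a difference of increments of $\mathsf M_i$ and $\hat{\mathsf M}_i$ [15]. Since $\sqrt\nu\,\ell\ge1$, an atom counted in $A_5$ has $\sup|\mathsf M_i|\ge c$ or $\sup|\hat{\mathsf M}_i|\ge c$ for some axis. Let $\mathsf N$ count the atoms that realize one fixed alternative among these six. Then $\sum_{z\in\mathcal Z}A_5$ is at most the sum of the six counts.

Put $\mathsf G=\int\sum(\text{jump rate})\,\varphi^2\,d\tau$. Stop each martingale when its modulus reaches $c$, multiply by independent random signs, and add. The exponential martingale, with $e^u-1-u\le u^2$, gives $\mathbb E[e^{-\mathsf G}\prod_i\cosh\mathsf M_i]\le1$ for the stopped values. Hence $\mathbb E\,e^{c'\mathsf N-\mathsf G}\le1$. The exponential martingale with jumps $-4\varphi^2$ gives $\mathbb E\,e^{2\mathsf G-4\sum\varphi^2}\le1$. Two applications of the Cauchy-Schwarz inequality, followed by the bound for (P1), yield

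$$
\mathbb E\,e^{c'\mathsf N/2}\le\big(\mathbb E\,e^{4\sum\varphi^2}\big)^{1/4}\le e^{C\varepsilon\mathcal N|\mathcal Z|}.
$$

Markov's inequality finishes the proof. ∎

***Isolated pairs —*** A *pair path* is a history of two atoms of equal color that always lie on a common site or bond. Between on-site endpoints, its weight equals its probability under the following *pair chain*, up to a factor depending only on its duration.

Let $w>0$ solve $w(2\lambda^2+w)=24\lambda^2$, so that $w=12+o(1)$.

- An on-site pair moves to each of its 12 labeled stretched states at rate $w/12$.
- A stretched pair contracts onto either end of its bond at rate $\lambda^2+w/2$.
- An on-site pair chooses a fresh uniform color at rate $6U_2\lambda^2/D$.

This is the ground-state transform of the two-atom Hamiltonian restricted to these states. The eigenfunction equals $1$ on site and $2\lambda/(2\lambda^2+w)$ on stretched states. The chain is reversible, with equal weight on all on-site states.

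If the time spent stretched is deleted, the position is a simple random walk with rate $w/12$ per direction. With probability $1-o(1)$, the pair stays within distance 2 of this walk for a time $4T$. In particular, transition probabilities over times at least $T/2$ are at most $C(\varepsilon)\ell^{-3}$.

A *probe* is a pair chain with a random drift. It runs from $(u,-\sigma)$ forward to time $-T/2$, or from $(u,\sigma)$ backward to time $T/2$, or from $(u,0)$ to one of the times $\pm T/2$. Its stretching rates in the directions $\pm e_i$ are multiplied by $1\pm\beta_i$. The vector $\beta$ is chosen so that the mean displacement of the associated walk is uniform in $[-100\ell,100\ell]^3$.

Given a set of occupied space-time points, called obstacles, the probe *succeeds* if:

1. it avoids the obstacles;
2. it stays within $110\ell$ of $u$ and ends on a site;
3. its likelihood ratio relative to the unbiased chain is at most a constant $C_1(\varepsilon)$.

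We have $\sqrt T\le\sqrt\varepsilon\,\ell$. The likelihood ratio has mean at most $e^{C|\beta|^2T}\le e^{C/\varepsilon}$ under the biased law. So conditions 2 and 3 hold with probability at least $0.99$, for small $\varepsilon$, a suitable $C_1$, small $\nu$ and large $\lambda$. By the local central limit theorem, the final site and color are within total variation $1/20$ of the uniform law on $(u+[-100\ell,100\ell]^3)\times\{1,2,3\}$.

Call $(u,\pm\sigma)$ *clear* if its probe succeeds with probability at least $0.9$. Call a site at time zero clear if both of its probes do. Removing obstacles preserves these properties.

Suppose $(u,-\sigma)$ and $(s,0)$ are clear, and $|u-s|\le4\ell$. Let $f$ and $f'$ be the laws at time $-T/2$ of their probes, restricted to success. The two uniform laws differ by at most $0.06$ in total variation. Hence $\sum\min(f,f')\ge1/2$ on the box around $u$, and so $\sum ff'\ge c\ell^{-3}$. Condition 3 and reversibility give, for all initial and final colors,

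$$
\mathbb P\big(\text{the unbiased chain goes from }(u,-\sigma)\text{ to }(s,0)\text{ and avoids the obstacles}\big)\ge c(\varepsilon)\ell^{-3}. \tag{9}
$$

Only paths within $110\ell$ of $u$ or $s$ are needed here. The same bound holds from $(s,0)$ to a clear point $(v,\sigma)$ with $|v-s|\le4\ell$.

Call two atoms *admissible* for $(z,\sigma)$ if, during $[-\sigma,\sigma]$, they follow a pair path in $\Lambda_z^*$, never share a site with a third atom, and begin and end on sites within $\ell$ of $\Lambda_z$. We call this path their *inner path* and its two endpoints their *anchors*.

**Lemma 5.** *Given $p_1>0$, one can choose $R,\eta,\varepsilon$ so that the following holds for small $\nu$ and large $\lambda$, whenever $\Lambda_z$ is regular.*

*(a) At least half of the sites of $\Lambda_z$ are clear at time zero, with all atoms as obstacles.*

*(b) There are at most $C\mathcal N$ admissible pairs for each $\sigma$. For a fraction at least $1-p_1$ of $\sigma\in[T,2T]$, at least $c\mathcal N$ of them have both anchors clear, with all other atoms as obstacles.*

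*Proof.* After its start, a probe can first meet an obstacle only by stretching onto it or by being hit by a hop. The probability of a first contact in a given time range, while condition 2 holds, is therefore at most

$$
C\int\mathfrak m(dx,d\tau)\,\mathbb P(\text{its walk is within distance 3 of }x\text{ at time }\tau)+o(1). \tag{10}
$$

The integral is over $\Lambda_z^*$ and that time range.

Summed over all starting sites, (10) is at most $CA_1+o(1)\le C\varepsilon\ell^3$. At most $A_1$ sites of $\Lambda_z$ are occupied at time zero, since each stays occupied for a unit time or sees a hop. Markov's inequality gives (a).

The upper bound in (b) follows from the bound on $A_1$. For the lower bound, $A_4-A_5\ge c\mathcal N$ when $\varepsilon$ is small. So there is a fixed set of at least $c\mathcal N$ atoms that stay within $\ell$ of $\Lambda_z$ at all times. Take $\sigma$ uniform, fix a large constant $\theta_0$, and discard atoms of this set in four steps.

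(i) Discard an atom that is not on a lonely site at both times $\pm\sigma$. The mean loss is at most $A_3/T\le C\eta\mathcal N$.

(ii) Discard a pair if an exceptional hop occurs within distance $R$ of it during $[-\sigma,\sigma]$. Until that happens, it follows a pair path and all other atoms stay farther than $R$ from it. One hop can thus spoil only a bounded number of pairs, and the loss is at most $CA_2\le CR^6\varepsilon\mathcal N$. The remaining pairs are admissible.

(iii) Discard a pair that makes more than $R/4$ hops in the first or last $\theta_0$ units of time. The mean loss is at most $C\theta_0A_1/(RT)\le C\theta_0\mathcal N/R$. For a remaining pair, other atoms stay at distance at least $3R/4$ from the anchor during that time. Its probe meets them during that time with probability at most $C\theta_0/R$.

(iv) Discard a pair if one of its probes has probability above $0.05$ of a first contact at a later time. For fixed $\beta$, the coordinates of the walk at lag $\theta$ are independent. Their laws are unimodal, with maximum at most $C\theta^{-1/2}$. Lonely sites are $r$-separated, so the probability in (10), summed over them, is at most $C(\theta^{-3/2}+r^{-3})$. Averaging over $\sigma$ bounds the mean loss by

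$$
\frac{CA_1}{T}\int_{\theta_0}^{2T}(\theta^{-3/2}+r^{-3})\,d\theta+o(1)\le C\mathcal N\Big(\theta_0^{-1/2}+\frac{\varepsilon}{\eta}\Big).
$$

Choose $\theta_0$, then $R$, then $\eta$, then $\varepsilon$. The total mean loss becomes an arbitrarily small multiple of $\mathcal N$, and the remaining anchors are clear. Markov's inequality gives (b). ∎

***Resampling —*** We next select a few pairs for each edge $e$ of the coarse torus. Give each edge one of its two cells as a home. Divide the edges into a bounded number of types, so that distinct edges of one type have disjoint enlarged homes. Independently, give each atom a uniform type and each edge a uniform time $\sigma_e\in[T,2T]$.

A pair is *eligible* for $e$ if it is admissible for the home of $e$ and $\sigma_e$, and both its atoms have the type of $e$. An atom belongs to at most one eligible pair. If $e$ has at least $c_2\mathcal N$ eligible pairs, select $M$ of them uniformly at random. Otherwise select none. Here $c_2$ is a small constant and $M$ will be large.

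Drop every selected pair that has an anchor within distance $d=\mathcal N^{1/4}$ of an anchor of another selected pair. Then repeat the following step until nothing changes. Take as obstacles the whole history except the inner paths of the remaining pairs. Drop a pair if one of its anchors is not clear, or if a cell of its edge has fewer than half of its sites clear. Call the survivors *active*.

Condition on the types, the times, the selection, the active set, and the history outside the active inner paths. Replacing those inner paths by other admissible ones changes no eligibility, and the dropping procedure never inspects them. By the factorization of weights, their conditional law is

$$
\bigotimes_j\pi_j\quad\text{conditioned on no collision}. \tag{11}
$$

Here $\pi_j$ is the pair-chain bridge between the anchors of $j$, conditioned to stay in the enlarged home and avoid the obstacles. A collision means that two pairs occupy the same site at the same time.

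A *slot* is a clear site at time zero together with a color. By (9), $\pi_j$ passes through any given slot of either cell of its edge with probability at least $c(\varepsilon)\ell^{-3}$. We can therefore write

$$
\pi_j=q_0\pi_j^{\rm flat}+(1-q_0)\pi_j^{\rm rest},\qquad 0<q_0=q_0(\varepsilon)\le\tfrac12 .
$$

Under $\pi_j^{\rm flat}$, the pair picks one of the two cells by a fair coin, picks a uniform slot there, and follows $\pi_j$ conditioned on that slot.

We realize the product law in (11) as follows.

1. Declare each active pair *flat* independently with probability $q_0$.
2. For each cell touched by an edge with active pairs, draw a list of $6M$ independent uniform slots.
3. For each flat pair and each list entry of its two cells, draw a *candidate* path from $\pi_j$ conditioned on that slot. Give each nonflat pair a single candidate from $\pi_j^{\rm rest}$.
4. Each flat pair tosses its coin. The $k_z$ pairs that choose cell $z$ take the first $k_z$ entries of its list, in label order, and follow the corresponding candidates.

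Different pairs use different list entries, so the resulting paths are independent with laws $\pi_j$. We then condition this construction on no collision of the paths actually followed. This recovers (11).

A *conflict* is a collision between candidates of different pairs that are not attached to the same list entry. Call a cell *closed* if an incident edge has fewer than $M_0$ flat pairs, or if a candidate attached to its list has a conflict. Other cells are *open*.

Let $\mathcal F$ contain all the data so far, except the coins on edges whose two cells are open. The occupants of closed cells are determined by $\mathcal F$, and only they and the nonflat pairs can collide. Thus the absence of collisions is determined by $\mathcal F$. We obtain two exact statements.

- Given $\mathcal F$, the hidden coins are independent and fair.
- Given $\mathcal F$, the unlabeled configuration at time zero is a fixed configuration together with one pair on each of the first $k_z$ slots of every cell.

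**Lemma 6.** *Given $p>0$ and $M_0$, one can choose $R,\eta,\varepsilon,M$ so that, for small $\nu$ and large $\lambda$, every set $\mathcal Z$ of cells is entirely closed with probability at most $p^{|\mathcal Z|}$.*

*Proof.* A cell can be closed for three reasons.

(I) The cell or a neighbor is not regular. Lemma 4 controls this jointly for any set of cells, and $\varepsilon\mathcal N\to\infty$.

(II) An incident edge has two regular cells but fewer than $c_3M$ active pairs, for a small constant $c_3$. Fix the history. Except with probability $p_1$, Lemma 5 supplies $c\mathcal N$ admissible pairs with clear anchors, out of at most $C\mathcal N$. With probability tending to one as $\mathcal N\to\infty$, at least $c_2\mathcal N$ of these are eligible. With probability tending to one as $M\to\infty$, at least $c_3M$ of these are selected.

Given the other selections, a selected pair violates the separation condition with probability at most $CMd^3/\mathcal N\to0$. A separated pair with clear anchors on such an edge is never dropped. So (II) has probability at most $Cp_1$. Given the history, these events are independent for sufficiently distant cells.

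(III) All incident edges have at least $c_3M$ active pairs, but the cell is closed. Work first under the product construction. Having too few flat pairs has probability below $p_1$ when $M$ is large.

To bound conflicts, cut each candidate at its slot, if it has one, and cut each resulting bridge in half. By (9) and the upper bound on transition probabilities, each piece has law at most $C(\varepsilon)$ times that of a free chain, run forward or backward from an anchor or slot.

Two independent free chains whose starting sites are at distance at least $d$ collide with probability at most $C/d+o(1)$. Indeed, it suffices to bound the expected time that their walks spend within a bounded distance of each other. For the random-walk kernel $\mathsf p_\theta$, the bounds $\int\mathsf p_\theta(x)\,d\theta\le C/|x|$ and $\theta\,\mathsf p_\theta(x)\le C/|x|$ cover equal and opposite time directions, respectively.

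Anchors of different active pairs are $d$-separated. A slot lies within distance $d$ of a given site with probability at most $Cd^3/\ell^3$. Each candidate can meet at most $CM^2$ others. The probability of a conflict near a given cell therefore tends to zero as $\lambda\to\infty$ and then $\nu\to0$.

To impose the conditioning, we use the distributional form of the Lovász local lemma [16, Theorem 2.1]. Suppose that forbidden events are functions of independent variables, that each shares variables with at most $\Delta$ others, and that each has probability at most $x(1-x)^\Delta$. Then conditioning on their absence multiplies the probability of any event by at most $(1-x)^{-n}$, where $n$ is the number of forbidden events sharing variables with it.

Take one forbidden event per edge, namely an actual collision involving one of its pairs. Then $\Delta$ is an absolute constant and $x$ can be arbitrarily small. So (III) occurs on a well-separated set $\mathcal Z'$ with probability at most $(Cp_1)^{|\mathcal Z'|}$.

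If all of $\mathcal Z$ is closed, one of the three reasons holds on a well-separated subset containing a fixed fraction of $\mathcal Z$. There are at most $2^{|\mathcal Z|}$ subsets. Taking $p_1$ small proves the lemma. ∎

***Random routes —*** Let $P_{\mathcal F}$ be the conditional law of the vector $k=(k_z)$ of counts. For two cells, define the overlap

$$
\Omega_{zz'}=\sum_{k\ge0}\sqrt{P_{\mathcal F}(k+1_z)\,P_{\mathcal F}(k+1_{z'})},
$$

where $1_z$ adds one to the count of cell $z$.

**Lemma 7.** *There are absolute constants $p,M_0,c>0$ such that, under the conclusion of Lemma 6 and for large $L'$, $\mathbb E\,\Omega_{zz'}\ge c$ whenever $z'-z\in2\mathbb Z^3$ and $0<|z-z'|\le L'/100$.*

*Proof.* We first bound the overlap by intersections of routes. Let $\gamma$ be a random self-avoiding path of open cells from $z$ to $z'$, with a law determined by $\mathcal F$. For an edge $e$ of $\gamma$, let $M_e\ge M_0$ be its number of flat pairs, and let $t_e$ of them choose its tail. Put

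$$
\mathsf D=\mathbb E_\gamma\prod_{e\in\gamma}\frac{2t_e}{M_e},\qquad \mathsf D'=\mathbb E_\gamma\prod_{e\in\gamma}\frac{2(M_e-t_e)}{M_e}.
$$

These are probability densities for the coins. The first forces one pair of each edge of $\gamma$ to its tail and leaves the others fair. The second forces one pair to its head. Hence $k-1_z$ under $\mathsf D$ has the same law $\mathsf Q$ as $k-1_{z'}$ under $\mathsf D'$.

By the Cauchy-Schwarz inequality, $\mathsf Q(j)^2\le P_{\mathcal F}(j+1_z)\,\mathbb E[\mathsf D^2;k=j+1_z\mid\mathcal F]$, and likewise for $z'$. Multiplying these bounds, taking fourth roots and summing gives

$$
1\le\Omega_{zz'}^{1/2}\big(\mathbb E[\mathsf D^2|\mathcal F]\,\mathbb E[\mathsf D'^2|\mathcal F]\big)^{1/4}.
$$

In either second moment, an edge used by just one of two routes contributes $1$, and a common edge contributes $1\pm1/M_e$. Therefore

$$
\Omega_{zz'}^{-1}\le\mathbb E_{\gamma,\gamma'}\,e^{|\gamma\cap\gamma'|/M_0}, \tag{12}
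$$

where $\gamma,\gamma'$ are independent routes and $|\gamma\cap\gamma'|$ counts their common cells.

We next construct routes, ignoring closed cells for the moment. Benjamini, Pemantle and Peres [10, Theorem 1.3] constructed a random infinite path $\gamma_0$ in $\mathbb Z^3$, with steps $e_1,e_2,e_3$, such that the number of common edges of two independent copies has an exponential tail.

Map these steps to $e_1,\ e_1+e_2,\ e_1+e_3$, and fill in the diagonal steps. The first $j$ steps then end on the plane $x_1=j$. Appending the mirror image in that plane gives a path from $0$ to $2je_1$. Three such legs, built from the same $\gamma_0$, give a path $\bar\gamma$ from $z$ to $z'$ within distance $2|z-z'|$ of $z$. For two independent copies,

$$
\mathsf I:=\sum_{u\in\bar\gamma,\,v\in\bar\gamma'}e^{-|u-v|}\le\langle\mathbf 1_{\gamma_0},\mathsf K\mathbf 1_{\gamma_0'}\rangle .
$$

Here $\mathbf 1_{\gamma_0}$ is the indicator of the edge set. The matrix $\mathsf K$ is deterministic and nonnegative, with uniformly bounded row and column sums. With $\phi_n=\mathbb E\,\mathbf 1_{\gamma_0}^{\otimes n}$, we get

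$$
\mathbb E\,e^{a\mathsf I}\le\sum_n\frac{a^n}{n!}\langle\phi_n,\mathsf K^{\otimes n}\phi_n\rangle\le\sum_n\frac{(a\|\mathsf K\|)^n}{n!}\|\phi_n\|^2\le C \tag{13}
$$

for a small absolute $a>0$. The last step holds because $\|\phi_n\|^2$ is the $n$th moment of the number of common edges.

Finally we add detours. Form *clusters* of closed cells by joining cells at distance 1. Let $\mathcal G$ be the event that no cluster has diameter above $L'/10$, and that none contains or encloses $z$ or $z'$. Counting connected sets gives $\mathbb P(\mathcal G)\ge1/2$ for small $p$ and large $L'$.

By Kesten's lemma [17], the cells at distance 1 from a finite cluster that can be joined to infinity by nearest-neighbor steps avoiding it form a nearest-neighbor connected set. These cells are open. On $\mathcal G$, replace the part of $\bar\gamma$ between its first and last visits to a cluster by a detour through this set. Repeat along the remaining path and erase loops. The result is a route $\gamma$ of open cells.

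Now form *groups* of closed cells by joining cells at distance at most 2. A common cell of $\gamma$ and $\gamma'$ either lies on both original paths, or is adjacent to a group that comes within distance 1 of both. Hence $|\gamma\cap\gamma'|\le\mathsf I+27\sum|\mathcal C|$, summed over such groups $\mathcal C$.

Fix the original paths and expand $\prod_{\mathcal C}[1+(e^{|\mathcal C|}-1)]$. Distinct groups are disjoint, so Lemma 6 gives

$$
\mathbb E\,e^{\sum|\mathcal C|}\le\exp\sum_{\mathcal C}(ep)^{|\mathcal C|}\le e^{C\sqrt p\,\mathsf I}.
$$

The middle sum is over all possible groups near both paths. For the last step, a group near both $u$ and $v$ has at least $\max(1,|u-v|/2)$ cells, and at most $C^n$ possible groups of size $n$ lie next to $u$.

Choose $M_0\ge27$ and $p$ so that $M_0^{-1}+C\sqrt p\le a$. Then (12) and (13) give $\mathbb E[\Omega_{zz'}^{-1};\mathcal G]\le C$. The Cauchy-Schwarz inequality yields $\mathbb E\,\Omega_{zz'}\ge\mathbb P(\mathcal G)^2/C$. ∎

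***Pair condensate —*** We now fix the constants in order: $p$ and $M_0$ by Lemma 7, then $R,\eta,\varepsilon,M$ by Lemma 6, and then $\nu_0$, $\lambda_0$ and $L_0$. The constants chosen before $\nu_0$ depend only on $U_2/U_0$, and we absorb them into $c$ and $C$.

For an occupation configuration $\zeta$, define a function on $\Lambda_z$ by $f_z^\zeta(x)=(\Theta_x\psi)(\zeta)$. It satisfies

$$
f_z^\zeta(x)\ge\sqrt2\sum_\alpha\psi(\zeta+2_{x\alpha})\ge0,
$$

where $2_{x\alpha}$ adds two atoms of color $\alpha$ at $x$. In particular $\langle\Theta_x^\dagger\Theta_y\rangle\ge0$ for all $x,y$, and

$$
\sum_{x\in\Lambda_z,\,y\in\Lambda_{z'}}\langle\Theta_x^\dagger\Theta_y\rangle=\sum_\zeta\|f_z^\zeta\|_1\|f_{z'}^\zeta\|_1. \tag{14}
$$

Let $\rho_z(\zeta)$ be the probability that $k_z\ge1$ and that deleting the pair on the last occupied slot of cell $z$ leaves $\zeta$ at time zero. Given the history, any particular pair is selected with probability at most $M/(c_2\mathcal N)$. Hence

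$$
\rho_z(\zeta)\le\frac{C}{\mathcal N}\sum_{x\in\Lambda_z,\alpha}\psi(\zeta+2_{x\alpha})^2\le\frac C{\mathcal N}\|f_z^\zeta\|_2^2 .
$$

Given $\mathcal F$, deleting from cell $z$ at counts $k+1_z$ leaves the same configuration as deleting from cell $z'$ at counts $k+1_{z'}$. The geometric mean is superadditive, so $\sum_\zeta\sqrt{\rho_z(\zeta)\rho_{z'}(\zeta)}\ge\mathbb E\,\Omega_{zz'}$. For the cells in Lemma 7 we conclude that

$$
\sum_\zeta\|f_z^\zeta\|_2\|f_{z'}^\zeta\|_2\ge c\mathcal N. \tag{15}
$$

It remains to pass from 2-norms to 1-norms. On low states, $\Theta_x^\dagger\Theta_x=6m_x$ and $(\Theta_x-\Theta_y)^\dagger(\Theta_x-\Theta_y)=6(m_x+m_y-X_b)\le CK_b$. Lemmas 1 and 3 therefore give

$$
\sum_\zeta\|f_z^\zeta\|_2^2\le C\mathcal N,\qquad\sum_\zeta\|\nabla f_z^\zeta\|_2^2\le C\nu\mathcal N .
$$

The configurations with $\|\nabla f\|_2^2>A\nu\|f\|_2^2$ in either cell contribute at most $C\mathcal N/\sqrt A$ to (15). For a large constant $A$ we may discard them.

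For the others, use $\nu\le C\ell^{-2}$ and the Nash inequality on a cell,

$$
\|f\|_2^{10/3}\le C\big(\|\nabla f\|_2^2+\ell^{-2}\|f\|_2^2\big)\|f\|_1^{4/3}.
$$

It gives $\|f\|_1\ge c\ell^{3/2}\|f\|_2$. Thus (14) is at least $c\mathcal N\ell^3=c\nu\ell^6$. Lemma 7 covers a fixed fraction of all pairs of cells, and the other pairs contribute nonnegatively. This proves (4) and completes the proof of the theorem. ∎

In conclusion, the antiferromagnetic spin-1 Bose-Hubbard model on the cubic lattice has a spin-singlet condensate for every $U_2/U_0>1/2$. A fixed fraction of the atoms condenses in pairs, while single-atom, spin and nematic correlations are short ranged. This confirms the prediction of Ref. [1] and the dynamical mean-field finding of Ref. [6] in an open parameter region of the full model. The theorem concerns ground states at low filling and weak tunneling, and we have not estimated $\nu_0$ or $\lambda_0$ numerically. It does not cover the rest of the window between the even lobes, or the finite-temperature transitions of Ref. [6].
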